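\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\wS}{\widetilde{\Sigma}}

\begin{document}
\title[Spectral gaps for all metrics]{Near optimal spectral gaps for all metrics on a surface}
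\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be a closed orientable surface of genus at least two and let $\varepsilon>0$. We construct a finite cover $Y$ of $\Sigma$ and a double cover $Y'\to Y$ such that, for every Riemannian metric on $\Sigma$, the new eigenvalues of $Y'\to Y$ are at least $1-\varepsilon$ times the bottom of the spectrum of the universal cover. In particular, a single flat unitary bundle has spectral gap at least $(1-\varepsilon)/4$ at every point of Teichm\"uller space. The proof produces finite dimensional representations of $\pi_1(\Sigma)$ which converge strongly to the regular representation uniformly along their orbits under all automorphisms. They come from cocycles that are random polynomials over $\F_2$. As an application, the spherical area of the regular representation is a limit of spherical areas of representations with finite image.
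\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This paper is about small eigenvalues of Laplacians twisted by unitary representations of surface groups. Let $\Sigma$ be a closed orientable surface of genus at least two, with fundamental group $\Gamma$. For a Riemannian metric $g$ on $\Sigma$ and a unitary representation $\rho$ of $\Gamma$, let $\lambda_0(g,\rho)$ be the bottom of the spectrum of the Laplacian on the associated flat bundle. Let $\lambda_0(\widetilde g)$ be the bottom of the spectrum of the universal cover, which is $1/4$ when $g$ is hyperbolic.

Hide and Magee \cite{hm23} showed that a random cover of a cusped hyperbolic surface has no new eigenvalue below $1/4-\varepsilon$. Their input was the theorem of Bordenave and Collins \cite{bc19} on \emph{strong convergence}. A sequence of unitary representations $\rho_j$ converges strongly if $\|\rho_j(z)\|\to\|\lambda(z)\|$ for all $z$ in the group algebra, where $\lambda$ is the regular representation. The result was extended to flat bundles in \cite{zar22}, to closed surfaces in \cite{lm25,mpvh25}, and to variable negative curvature in \cite{hmn25}. We refer to \cite{mag25} for a survey, and to \cite{gkm26,hp26} for recent related work on group extensions and on double covers.

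In these spectral gap theorems the metric is chosen first and the representation afterwards. We ask whether the order can be reversed.

\begin{question}\label{qn}
Given $\varepsilon>0$, is there a finite dimensional unitary representation $\rho$ of $\Gamma$ such that $\lambda_0(h,\rho)\geq 1/4-\varepsilon$ for \emph{every} hyperbolic metric $h$ on $\Sigma$?
\end{question}

A generic representation fails completely. Changing $h$ by a diffeomorphism amounts to changing $\rho$ by an automorphism of $\Gamma$. By the ergodicity theorems of Goldman \cite{gol97} and Pickrell and Xia \cite{px02}, the orbit of almost every $\rho:\Gamma\to\mathrm{SU}(d)$ accumulates at the trivial representation, so that $\inf_h\lambda_0(h,\rho)=0$. We have not seen Question \ref{qn} in print in this form, but it is the linear form of a problem that arises from the work of Song \cite{son24}, whose spherical area is an infimum of energies over Teichm\"uller space. The closest constructions we know with a property holding along a whole orbit are those of Malestein and Putman \cite{mp19} and Klukowski \cite{klu25}, who find covers whose rational homology is not spanned by lifts of simple closed curves. They concern one curve at a time.

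We answer Question \ref{qn} affirmatively, with no condition on the curvature (cf. Theorem \ref{theorem main}).

\begin{theorem}\label{theorem1}
For every $\varepsilon>0$ there is a unitary representation $\rho$ of $\Gamma$ by signed permutation matrices such that
\[\lambda_0(g,\rho)\geq(1-\varepsilon)\,\lambda_0(\widetilde g)\]
for every Riemannian metric $g$ on $\Sigma$. Equivalently, there are a finite cover $Y\to\Sigma$ and a double cover $Y'\to Y$ whose new eigenvalues are at least $(1-\varepsilon)\lambda_0(\widetilde g)$ for every metric $g$ pulled back from $\Sigma$.
\end{theorem}

For the representations $\rho_r$ that we construct, $\lambda_0(h,\rho_r)$ tends to $1/4$ uniformly on Teichm\"uller space (cf. Corollary \ref{corollary hyperbolic}). Theorem \ref{theorem1} rests on the following statement about $\Gamma$ (cf. Corollary \ref{corollary strong}).

\begin{theorem}\label{theorem2}
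There are representations $\rho_r$ of $\Gamma$ by signed permutation matrices such that, for every $z\in\C[\Gamma]$,
\[\lim_{r\to\infty}\ \sup_{\alpha\in\Aut(\Gamma)}\Big|\,\|\rho_r(\alpha(z))\|-\|\lambda(z)\|\,\Big|=0.\]
\end{theorem}

The proof of Theorem \ref{theorem2} is a union bound over an orbit. We first show that a random double cover of a suitable $Y$ is bad only with very small probability. Random signings of graphs were studied in \cite{bl06,mop20,ow20}. Our estimate combines the proof of Haagerup's inequality \cite{haa79} with a sampling of walls, in the spirit of \cite{ags12}. We then make the orbit smaller than the inverse of this probability. For this, $Y$ is taken to be an $\F_2^m$-cover of a much smaller surface, and the signs are polynomials of degree at most $2m/3$ on $\F_2^m$. Such polynomials form a subspace of very small codimension, and yet their orbits are very small. The dimension count behind this is that of Croot, Lev and Pach \cite{clp17} and Ellenberg and Gijswijt \cite{eg17}. To deduce Theorem \ref{theorem1} we must handle pinching curves and arbitrary conformal factors. We do so by moving a section to the universal cover without changing its pointwise norm.

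As an application we consider the spherical area of \cite{son24},
\[\Area(\Sigma,\rho)=\inf_{h}\ \inf_{u}\ \frac12\int_\Sigma|du|_h^2\,dA_h,\]
where $h$ runs over the hyperbolic metrics and $u$ over the $\rho$-equivariant maps from the universal cover to the unit sphere. It equals $\frac{\pi}{4}|\chi(\Sigma)|$ for the regular representation, and it vanishes for almost every $\rho:\Gamma\to\mathrm{SU}(d)$ for the reason given above. We prove the following (cf. Section \ref{section area}).

\begin{theorem}\label{theorem3}
The representations $\rho_r$, which have finite image, satisfy
\[\lim_{r\to\infty}\Area(\Sigma,\rho_r)=\frac{\pi}{4}|\chi(\Sigma)|.\]
\end{theorem}

\begin{remark}
Theorem \ref{theorem1} says nothing about the new eigenvalues of the intermediate cover $Y\to\Sigma$. We do not know whether $\rho$ can be taken to be the orthogonal complement of the constants in a permutation representation.
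\end{remark}

\section{Notations}

Let $n$ be twice the genus of $\Sigma$. We obtain $\Sigma$ by gluing the opposite sides of a regular hyperbolic $2n$-gon with angles $\pi/n$. This gives a cell structure with one vertex, one face, and $n$ edges $a_1,\dots,a_n$ which generate $\Gamma$. The universal cover $\wS$ is tiled by regular polygons, and its $1$-skeleton is the Cayley graph of $\Gamma$. We write $B_r$ for the set of elements of word length at most $r$. An edge is \emph{$r$-close} to a vertex $y$ if it lies on an edge path of length at most $r$ starting at $y$.

Finite covers of $\Sigma$ need not be connected. We use the same letter $Y$ for a cover and for its set of vertices, which is a right $\Gamma$-set. If $V$ is an $\F_2$-vector space, $Z^1(Y,V)$ is the space of cellular $1$-cocycles, and $Z^1(Y)=Z^1(Y,\F_2)$. Summing along paths identifies it with the space of maps $f:Y\times\Gamma\to V$ such that
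\[f(y,\gamma\gamma')=f(y,\gamma)+f(y\gamma,\gamma').\]
A cocycle $f$ defines the cover $Y_f=Y\times V$, with $(y,v)\gamma=(y\gamma,v+f(y,\gamma))$. When $V=\F_2$ it also defines a representation $\sigma_f$ of $\Gamma$ on $\ell^2(Y)$ by signed permutation matrices,
\[(\sigma_f(\gamma)u)(y)=(-1)^{f(y,\gamma)}u(y\gamma).\]
For $f=0$ we write $\sigma_Y$.

A \emph{section} of a unitary representation $\rho$ is a smooth map $u$ from $\wS$ to the space of $\rho$ with $u(\gamma x)=\rho(\gamma)u(x)$. Its energy $E_g(u)=\int_\Sigma|du|_g^2\,dA_g$ depends only on the conformal class of $g$, and
\[\lambda_0(g,\rho)=\inf_{u\neq0}\ E_g(u)\Big/\int_\Sigma|u|^2dA_g.\]
Sections of $\sigma_f$ are the odd functions on the double cover $Y_f\to Y$, so $\lambda_0(g,\sigma_f)$ is its smallest new eigenvalue. A section $u$ of a multiple of $\lambda$ unfolds to a Hilbert space valued function on $\wS$ with the same $L^2$-norm and energy. For such a section we therefore have
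\begin{equation}\label{equation regular}
\lambda_0(\widetilde g)\int_\Sigma|u|^2dA_g\leq E_g(u).
\end{equation}

For an integer $r\geq1$ we put
\[\Theta_r(\rho)=\sup\{\|\rho(b)\| : b\in\C[\Gamma]\text{ supported in }B_r,\ \|b\|_2\leq1\}.\]
The letter $C$ stands for positive constants depending only on $\Sigma$, and $C_r$ for constants that may also depend on $r$. Logarithms are to base $2$.

\section{Random double covers}\label{section random}

The integer $r\geq1$ is fixed until Corollary \ref{corollary strong}.

\subsection{Walls}

A \emph{wall} of $\wS$ is the perpendicular bisector of an edge. In each tile that it meets, it joins the midpoints of two opposite sides. Its stabilizer in $\Gamma$ is infinite cyclic, and its image in $\Sigma$ is one of $n$ simple closed curves $c_1,\dots,c_n$, where $c_i$ meets the $1$-skeleton once, on $a_i$. A wall of a cover $Y$ is a component of the preimage of one of the $c_i$. Every edge of $Y$ is crossed by exactly one wall, and the indicator function of the edges crossed by a given wall belongs to $Z^1(Y)$.

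\begin{definition}
A cover $Y$ is \emph{$r$-separated} if every covering map $\wS\to Y$ over $\Sigma$ (onto a component of $Y$) is injective on the set of walls which cross an edge $r$-close to $1$.
\end{definition}

A cover of an $r$-separated cover is $r$-separated.

\begin{lemma}\label{lemma walls}
\begin{enumerate}
\item A wall of $\wS$ crosses at most $Cr$ edges $r$-close to $1$.
\item A shortest edge path in $\wS$ crosses each wall at most once.
\item There is a characteristic subgroup $K_r$ of finite index in $\Gamma$ such that $K_r\backslash\Gamma$ is $r$-separated.
\end{enumerate}
\end{lemma}
\begin{proof}
The crossings are equally spaced along a wall, and the edges in (1) lie in a hyperbolic ball of radius $Cr$. For (2), note that the reflection in a wall preserves the tiling. If a path crosses the wall twice, then deleting the two crossing edges and reflecting the part between them shortens it.

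For (3), let $K$ be normal. Two distinct walls $W$ and $W'$ have the same image in $K\backslash\wS$ only if $W'=\gamma W$ for some $\gamma\notin\mathrm{Stab}(W)$, and in that case exactly when $\gamma\in K\,\mathrm{Stab}(W)$. Only finitely many pairs are involved, and cyclic subgroups of $\Gamma$ are closed in the profinite topology \cite{sco78}. Hence any small enough characteristic subgroup of finite index will do.
\end{proof}

\subsection{A large deviation estimate}

\begin{definition}
A cover $Y$ is \emph{$(s,\theta)$-sparse} if
\[|\langle\sigma_Y(b)v,u\rangle|\leq\theta\,\|b\|_2\|u\|\|v\|\]
whenever $b$ is supported in $B_r$ and $u,v$ are supported in a common set of at most $s$ vertices.
\end{definition}

Let $\mathcal W$ be the set of walls of $Y$. We identify subsets of $\mathcal W$ with elements of $\F_2^{\mathcal W}$. Let $\omega(y,\gamma)$ be the set of walls crossed an odd number of times by the lift of $\gamma$ starting at $y$. This is a cocycle, so $\Gamma$ acts on $\Omega=Y\times\F_2^{\mathcal W}$ by $(y,\omega)\gamma=(y\gamma,\omega+\omega(y,\gamma))$. Let $\Omega_t$ be the set of $(y,\omega)$ with $|\omega|\leq t$.

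\begin{lemma}\label{lemma lamplighter}
Suppose that $Y$ is $r$-separated and $(s,\theta)$-sparse, and that each of its walls crosses at most $w$ edges. Let $t$ satisfy $2tw|B_{2r}|\leq s$, and let $u,v\in\ell^2(\Omega)$ be non-negative unit vectors supported in $\Omega_t$. Then the function $c(\gamma)=\sum_{\xi\in\Omega}u(\xi)v(\xi\gamma)$ satisfies
\[\|c\|_{\ell^2(B_r)}\leq6\theta+Cr^3.\]
\end{lemma}
\begin{proof}
Say that a wall is \emph{near} $y$ if it crosses an edge $r$-close to $y$, and that $\xi=(y,\omega)$ is \emph{crowded} if at least $2r$ walls of $\omega$ are near $y$. Write $c=c'+c''$, where $c'$ collects the terms in which $\xi$ or $\xi\gamma$ is crowded. In what follows $\gamma\in B_r$, $\xi=(y,\omega)$ and $\xi\gamma=(y',\omega')$, so that $|\omega+\omega'|\leq r$.

We first treat $c'$. Let $I$ be a random subset of $\mathcal W$, containing each wall independently with probability $1/(2r)$. If $\xi$ or $\xi\gamma$ is crowded, then at least $r$ walls of $\omega\cap\omega'$ are near $y$ or $y'$. The probability that $I$ contains one of them and is disjoint from $\omega+\omega'$ is at least $\frac12(1-e^{-1/2})>\frac16$. When this happens, $\omega\cap I$ and $\omega'\cap I$ are the same set $J$. Moreover $y$ and $y'$ both belong to the set $S_J$ of vertices within distance $2r$ of an endpoint of an edge crossed by a wall of $J$. If $|J|\leq t$ then $|S_J|\leq 2tw|B_{2r}|\leq s$. For $J\subset I$ put
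\[u_J(y)=\mathbf 1_{S_J}(y)\Big(\sum_{\omega\cap I=J}u(y,\omega)^2\Big)^{1/2},\]
and define $v_J$ in the same way. These vanish if $|J|>t$. For fixed $y$ and $\gamma$ the map $\omega\mapsto\omega'$ is injective, so the Cauchy--Schwarz inequality gives
\[c'(\gamma)\leq6\,\Ex_I\sum_{J\subset I}\sum_{y}u_J(y)v_J(y\gamma).\]
Since $Y$ is sparse, $\|c'\|_{\ell^2(B_r)}\leq6\theta\,\Ex_I\sum_J\|u_J\|\|v_J\|\leq6\theta$.

We now treat $c''$. If $\xi$ is not crowded, consider the covering $\wS\to Y$ sending $1$ to $y$. Let $A(\xi)\subset\Gamma$ consist of $1$ and of the endpoints of those edges $r$-close to $1$ whose image is crossed by a wall of $\omega$. By separation and Lemma \ref{lemma walls}(1), $|A(\xi)|\leq Cr^2$. Hence the function
\[\bar u(x)=\Big(\sum_{\xi\text{ not crowded},\ x\in A(\xi)}u(\xi)^2\Big)^{1/2}\]
on $\Gamma$ satisfies $\|\bar u\|^2\leq Cr^2$, and so does the analogous $\bar v$.

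For each $\gamma\in B_r$ fix a shortest path $1=\gamma_0,\gamma_1,\dots,\gamma_{|\gamma|}=\gamma$. By Lemma \ref{lemma walls}(2) and separation, the edges of its image starting at $y$ are crossed by distinct walls of $Y$. Each of these walls therefore belongs to exactly one of $\omega$ and $\omega'$. Let $i$ be the last index such that the wall of the $i$-th edge is in $\omega$, with $i=0$ if there is none. Then either $i=|\gamma|$ or the wall of the next edge is in $\omega'$. Thus, if neither $\xi$ nor $\xi\gamma$ is crowded, we have $\gamma_i\in A(\xi)$ and $\gamma^{-1}\gamma_i\in A(\xi\gamma)$. By the Cauchy--Schwarz inequality,
\[c''(\gamma)\leq\sum_{i=0}^{|\gamma|}\bar u(\gamma_i)\,\bar v(\gamma^{-1}\gamma_i).\]
For fixed $i$ the pair $(\gamma_i,\gamma^{-1}\gamma_i)$ determines $\gamma$. Therefore $\|c''\|_{\ell^2(B_r)}\leq(r+1)\|\bar u\|\|\bar v\|\leq Cr^3$.
\end{proof}

\begin{proposition}\label{proposition deviation}
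Let $Y$ be as in Lemma \ref{lemma lamplighter}, let $\tau$ be any finite dimensional unitary representation of $\Gamma$, and let $f$ be uniformly distributed in $Z^1(Y)$. Then
\[\Prob\big(\Theta_r(\sigma_f\otimes\tau)>C(\theta+r^3)\big)\leq C_r\,|Y|\dim\tau\cdot2^{-s/(C_rw)}.\]
\end{proposition}
\begin{proof}
Let $L$ be the largest even integer with $2rLw|B_{2r}|\leq s$. We may assume $L\geq2$, as otherwise the bound is trivial. Let $b=b^*$ be supported in $B_r$ with $\|b\|_2\leq1$. We have
\[\Tr(\sigma_f\otimes\tau)(\gamma)=\Tr\,\tau(\gamma)\sum_{y\gamma=y}(-1)^{f(y,\gamma)}.\]
The expectation of $(-1)^{f(y,\gamma)}$ is zero unless every cocycle vanishes at $(y,\gamma)$, and this forces $\omega(y,\gamma)=\emptyset$. With $T=\sigma_\Omega(|b|)$, it follows that
\[\Ex\,\Tr\big((\sigma_f\otimes\tau)(b)^L\big)\leq\dim\tau\sum_{y\in Y}\langle T^L\delta_{(y,\emptyset)},\delta_{(y,\emptyset)}\rangle.\]
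A walk of $L$ steps in $B_r$ starting at $(y,\emptyset)$ stays in $\Omega_{rL}$, so $T$ may be replaced by its compression to $\Omega_{rL}$. By Lemma \ref{lemma lamplighter}, this compression has norm at most $\theta'=6\theta+Cr^3$. Markov's inequality now gives
\[\Prob\big(\|(\sigma_f\otimes\tau)(b)\|>2\theta'\big)\leq|Y|\dim\tau\cdot2^{-L}.\]
Apply this to a $\frac12$-net, of size at most $5^{|B_r|}$, in the unit ball of the self-adjoint elements supported in $B_r$. Outside the union of these events, all elements of that ball act with norm at most $4\theta'$, and hence $\Theta_r(\sigma_f\otimes\tau)\leq8\theta'$.
\end{proof}

\section{Two auxiliary covers}\label{section covers}

From now on $\ell\geq r$ is an integer which is large in terms of $r$.

\subsection{A characteristic cover}

We need a characteristic cover which is sparse on a scale much larger than the logarithm of its degree. The specialization argument below is standard in the study of residual finiteness growth (see \cite{bm15}). We use positive characteristic in order to keep the walls short.

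\begin{lemma}\label{lemma base}
There is a characteristic subgroup $K\subset K_r$ of finite index, with $K\cap B_\ell=\{1\}$, such that $X=K\backslash\Gamma$ has the following properties.
\begin{enumerate}
\item $\log|X|\leq\ell^{C}$, and each wall of $X$ crosses at most $\ell^{C}$ edges.
\item $X$ is $(2^{\ell/r-2},Cr^3)$-sparse.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $\Gamma$ is fully residually free \cite{bau62,bau67}, and $\SL_2(\F_2(t))$ contains a non-abelian free group. Taking an ultraproduct, we embed $\Gamma$ in $\SL_2$ of a field of characteristic $2$, which may be assumed finitely generated. Restriction of scalars then gives an embedding $\Gamma\subset\GL_d(\F_2(t_1,\dots,t_e))$. Let $P\neq0$ be a common denominator of the entries of the $a_i^{\pm1}$.

If $1\neq\gamma\in B_\ell$, then $P^\ell(\gamma-1)$ has a non-zero polynomial entry $Q$, and $\deg(PQ)\leq C\ell$. Let $q$ be the least power of $2$ exceeding this bound. Then $PQ$ is non-zero at some point of $\F_q^e$, and evaluation at this point is a homomorphism $\Gamma\to G=\GL_d(\F_q)$ which does not kill $\gamma$. Let $K$ be the intersection of $K_r$ with the kernels of all homomorphisms $\Gamma\to G$. It is characteristic, and $\Gamma/K$ embeds in $\Gamma/K_r\times G^{|G|^n}$. A wall of $X$ crosses no more edges than the exponent of $\Gamma/K$, which is at most $[\Gamma:K_r]\,|G|$. Since $|G|\leq(C\ell)^{d^2}$, we obtain (1).

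For (2), we may replace $b$ by $|b|+|b|^*$ at the cost of a factor $2$, and so assume that $b$ is non-negative and self-adjoint. Let $L$ be the largest even integer with $rL\leq\ell$, and let $|S|\leq2^L$. As $K$ is normal and $K\cap B_\ell=\{1\}$,
\[\|\mathbf 1_S\sigma_X(b)\mathbf 1_S\|^L\leq\sum_{x\in S}\langle\sigma_X(b^L)\delta_x,\delta_x\rangle=|S|\,b^L(1)\leq(2\|\lambda(b)\|)^L.\]
Finally $\|\lambda(b)\|\leq Cr^3\|b\|_2$, by Haagerup's inequality for hyperbolic groups \cite{har88}.
\end{proof}

\subsection{Elementary abelian covers}

Let $N=n|X|$ be the number of edges of $X$. It tends to infinity with $\ell$. We set
\[k=\lceil25\log N\rceil,\qquad m=3k,\qquad V=\F_2^m.\]
For $\pi\in Z^1(X,V)$, Fourier expansion along $V$ gives
\begin{equation}\label{equation fourier}
\sigma_{X_\pi}=\sigma_X\oplus\bigoplus_{0\neq\chi\in V^*}\sigma_{\chi\circ\pi}.
\end{equation}
We call $\pi$ \emph{good} if $\Theta_r(\sigma_{\chi\circ\pi})\leq C'r^3$ for all $\chi\neq0$, where $C'$ is a large constant depending only on $\Sigma$.

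\begin{lemma}\label{lemma good}
\begin{enumerate}
\item At least half of the elements of $Z^1(X,V)$ are good.
\item There is a constant $C''$, depending only on $\Sigma$, with the following property. If $\pi$ is good, $\tau$ is a finite dimensional unitary representation and $f$ is uniform in $Z^1(X_\pi)$, then
\[\Prob\big(\Theta_r(\sigma_f\otimes\tau)>C''r^3\big)\leq C_r\,2^mN\dim\tau\cdot2^{-2^m/(C_rN)}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
If $\pi$ is uniform and $\chi\neq0$, then $\chi\circ\pi$ is uniform in $Z^1(X)$. By Proposition \ref{proposition deviation} and Lemma \ref{lemma base}, the logarithm of the probability that $\pi$ is not good is at most
\[m+\log(C_r|X|)-\frac{2^{\ell/r-2}}{C_r\ell^{C}}.\]
The first two terms grow at most polynomially in $\ell$, which proves (1).

Let $\pi$ be good, and let $u,v$ be unit vectors supported in a set $S\subset X_\pi$. Their projections to the first summand of (\ref{equation fourier}) have squared norm at most $|S|/2^m$. Thus
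\[|\langle\sigma_{X_\pi}(b)v,u\rangle|\leq C'r^3\|b\|_2+\|b\|_1|S|/2^m\]
for $b$ supported in $B_r$, and $X_\pi$ is $(2^m/|B_r|,\,C'r^3+1)$-sparse. It is $r$-separated. Since $V$ has exponent $2$, each of its walls crosses at most $2N$ edges. Proposition \ref{proposition deviation} now gives (2).
\end{proof}

\section{Strong convergence along orbits}\label{section orbits}

\subsection{The action of automorphisms}\label{subsection action}

Since $K$ is characteristic, each $\alpha\in\Aut(\Gamma)$ acts on $X$, and $\alpha(x\gamma)=\alpha(x)\alpha(\gamma)$. For $\pi\in Z^1(X,V)$ and $f\in Z^1(X_\pi)$ put
\[\pi^\alpha(x,\gamma)=\pi(\alpha(x),\alpha(\gamma)),\qquad f^\alpha((x,v),\gamma)=f((\alpha(x),v),\alpha(\gamma)).\]
Then $f\mapsto f^\alpha$ is a linear isomorphism from $Z^1(X_\pi)$ to $Z^1(X_{\pi^\alpha})$, and $\sigma_f\circ\alpha\simeq\sigma_{f^\alpha}$.

We record $f$ as the $N$-tuple of functions $v\mapsto f((x,v),a_i)$ on $V$, one for each edge $(x,a_i)$ of $X$. The group algebra $R=\F_2[V]$ acts on functions on $V$ by translation. Write each $\alpha(a_i)$ as a word in the generators. The path which spells this word from $(\alpha(x),v)$ lies over a path of $X$ that does not depend on $v$, and its $V$-coordinates differ from $v$ by constants. Hence there is a matrix $M(\alpha,\pi)\in\mathrm{M}_N(R)$ such that
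\begin{equation}\label{equation jacobian}
f^\alpha=M(\alpha,\pi)f\qquad\text{for all }f\in Z^1(X_\pi).
\end{equation}

An automorphism can turn a good $\pi$ into a bad one. We deal with this by using several at once.

\begin{lemma}\label{lemma several}
Let $p=N^2+1$. There are $\pi_1,\dots,\pi_p\in Z^1(X,V)$ such that, for every $\alpha\in\Aut(\Gamma)$, at least one of the $\pi_j^\alpha$ is good.
\end{lemma}
\begin{proof}
The map $\pi\mapsto\pi^\alpha$ on $Z^1(X,V)=Z^1(X)\otimes V$ is induced by a linear automorphism of $Z^1(X)$. As $\dim Z^1(X)\leq N$, there are at most $2^{N^2}$ such maps. Choose the $\pi_j$ independently and uniformly. By Lemma \ref{lemma good}(1), each of these maps makes all of them bad with probability at most $2^{-p}$.
\end{proof}

\subsection{Polynomial cocycles}

Let $P_j$ be the space of polynomial functions $V\to\F_2$ of degree at most $j$. Let $\m$ be the augmentation ideal of $R$, and put $D=\sum_{i\leq k}\binom mi$.

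\begin{lemma}\label{lemma polynomials}
We have $\m^kP_{2k}\subset P_k$. The dimension of $P_k$, the dimension of $R/\m^k$, and the codimension of $P_{2k}$ in the space of all functions are at most $D$. Moreover $D\leq2^mN^{-6}$.
\end{lemma}
\begin{proof}
We have $R=\F_2[\partial_1,\dots,\partial_m]/(\partial_1^2,\dots,\partial_m^2)$, where $\partial_i$ is the difference operator in the $i$-th coordinate. The $\partial_i$ generate $\m$ and lower the degree. The three dimensions are found by counting square-free monomials, using $m-2k=k$ for the last one. The binary entropy of $1/3$ is less than $0.92$, so $D\leq2^{0.92m}$, while $2^{0.08m}=2^{0.24k}\geq N^6$.
\end{proof}

We can now carry out the construction.

\begin{theorem}\label{theorem construction}
There are a connected finite cover $Y$ of $X$ and a cocycle $f\in Z^1(Y)$ such that $\Theta_r(\sigma_f\circ\alpha)\leq C''r^3$ for all $\alpha\in\Aut(\Gamma)$.
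\end{theorem}
\begin{proof}
Fix $\pi_1,\dots,\pi_p$ as in Lemma \ref{lemma several}, and let $Z_j=Z^1(X_{\pi_j})\cap P_{2k}^N$. By Lemma \ref{lemma polynomials}, $Z_j$ has index at most $2^{ND}$ in $Z^1(X_{\pi_j})$. Choose $f_j\in Z_j$ independently and uniformly. We claim that, with positive probability,
\begin{equation}\label{equation goal}
\Theta_r(\sigma_{f_1^\alpha}\otimes\dots\otimes\sigma_{f_p^\alpha})\leq C''r^3\qquad\text{for all }\alpha\in\Aut(\Gamma).
\end{equation}

Call $\alpha$ and $\beta$ equivalent if $\pi_j^\alpha=\pi_j^\beta$ and $M(\alpha,\pi_j)\equiv M(\beta,\pi_j)$ modulo $\m^k$ for all $j$. This relation does not involve the $f_j$, and it has at most $2^{p(mN+N^2D)}$ classes. Fix a representative $\beta$ of each class. If $\alpha$ is equivalent to $\beta$, then (\ref{equation jacobian}) and Lemma \ref{lemma polynomials} show that
\[f_j^\alpha=f_j^\beta+e_j,\qquad e_j\in Z^1(X_{\pi_j^\beta})\cap P_k^N.\]
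For each $\beta$ there are at most $2^{pND}$ tuples $(e_j)$ in these spaces. So if (\ref{equation goal}) fails, then one of at most $2^{p(mN+N^2D+ND)}$ events
\begin{equation}\label{equation event}
\Theta_r(\sigma_{f_1^\beta+e_1}\otimes\dots\otimes\sigma_{f_p^\beta+e_p})>C''r^3
\end{equation}
occurs, where now $\beta$ and the $e_j$ are fixed.

Consider one of these events. Choose $i$ such that $\pi_i^\beta$ is good, condition on the $f_j$ with $j\neq i$, and let $\tau$ be the tensor product of the corresponding factors. Then $\dim\tau\leq(2^mN)^{p-1}$. The cocycle $f_i^\beta+e_i$ is uniform on a coset of a subgroup of index at most $2^{ND}$ in $Z^1(X_{\pi_i^\beta})$. By Lemma \ref{lemma good}(2), the probability of (\ref{equation event}) is at most
\[2^{ND}\,C_r\,(2^mN)^p\,2^{-2^m/(C_rN)}.\]
We sum over the events, using $p=N^2+1$, $m\leq D$ and $D\leq2^mN^{-6}$. The logarithm of the probability that (\ref{equation goal}) fails is then at most
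\[CN^4D+\log C_r-\frac{2^m}{C_rN}\leq\log C_r-\frac{2^m}{N}\Big(\frac1{C_r}-\frac CN\Big),\]
which is negative for large $\ell$. This proves the claim.

The representation $\sigma_{f_1}\otimes\dots\otimes\sigma_{f_p}$ is attached to a cocycle on the $\Gamma$-set $\prod_jX_{\pi_j}$. We take for $Y$ any orbit, and for $f$ the restriction of this cocycle. Then $\sigma_f$ is a subrepresentation, and the theorem follows from (\ref{equation goal}).
\end{proof}

For each $r$ we fix such a pair $(Y,f)$ and write $\rho_r=\sigma_f$. We denote by $K(r)$ the subgroup $K$ used in its construction. It is characteristic, it contains the stabilizers of the points of $Y$, and $K(r)\cap B_r=\{1\}$. The next statement is equivalent to Theorem \ref{theorem2}.

\begin{corollary}\label{corollary strong}
For any sequence $\alpha_r\in\Aut(\Gamma)$, the representations $\rho_r\circ\alpha_r$ converge strongly.
\end{corollary}
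\begin{proof}
Let $z\in\C[\Gamma]$, choose $c\geq1$ such that $z^*z$ is supported in $B_c$, and put $j=\lfloor r/c\rfloor$ and $b=(z^*z)^j$. The trace of $\rho_r\circ\alpha_r$ vanishes outside $K(r)$, hence on $B_r\setminus\{1\}$. Together with Theorem \ref{theorem construction}, this gives
\[b(1)\leq\|\rho_r(\alpha_r(z))\|^{2j}\leq C''r^3\|b\|_2\leq C''r^3\|\lambda(z)\|^{2j}.\]
As $r\to\infty$, the $2j$-th roots of both ends tend to $\|\lambda(z)\|$.
\end{proof}

\section{The spectral gap}\label{section gap}

\subsection{Almost intertwining isometries}

Let $\Reg=\ell^2(\Gamma)\otimes\ell^2(\mathbb N)$, and denote again by $\lambda$ the action of $\Gamma$ on the first factor. We use strong convergence through the following standard consequence.

\begin{lemma}\label{lemma intertwiner}
Let $(\tau_j,H_j)$ be a strongly convergent sequence of finite dimensional unitary representations. Let $B\subset\Gamma$ be finite, $d\geq1$ and $\eta>0$. If $j$ is large, then for every subspace $W\subset H_j$ of dimension at most $d$ there is a linear isometry $J:H_j\to\Reg$ such that
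\[\|J\tau_j(\gamma)w-\lambda(\gamma)Jw\|\leq\eta\|w\|\qquad(\gamma\in B,\ w\in W).\]
\end{lemma}
\begin{proof}
We may assume $1\in B$. If the lemma fails, then along a subsequence it fails for subspaces $W_j$ of the same dimension, say $d$. Let $(w_{j,a})_{a\leq d}$ be an orthonormal basis of $W_j$. After a further extraction, the limits $\varphi_{ab}(z)=\lim_j\langle\tau_j(z)w_{j,b},w_{j,a}\rangle$ exist for all $z\in\C[\Gamma]$, and $|\varphi_{ab}(z)|\leq\|\lambda(z)\|$. Hence $(z_{ab})\mapsto\frac1d\sum\varphi_{ab}(z_{ab})$ extends to a state of $\mathrm M_d(C^*_{\mathrm{red}}(\Gamma))$. Every such state is a weak$^*$ limit of vector states of $\Reg^d$. So we can find $w_1',\dots,w_d'\in\Reg$ such that the families
\[(\tau_j(\gamma)w_{j,a})_{\gamma\in B,\,a\leq d}\qquad\text{and}\qquad(\lambda(\gamma)w'_a)_{\gamma\in B,\,a\leq d}\]
have Gram matrices as close as we like, for large $j$. A finite family is isometric to the columns of the square root of its Gram matrix, and $\Reg$ is infinite dimensional. Therefore some isometry $J:H_j\to\Reg$ takes the first family as close as we like to the second. Then $J\tau_j(\gamma)w_{j,a}$ and $\lambda(\gamma)Jw_{j,a}$ are both close to $\lambda(\gamma)w'_a$, a contradiction.
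\end{proof}

\subsection{Moving sections to the universal cover}

We say that a sequence of hyperbolic metrics $h_j$ on $\Sigma$ is \emph{convergent} if there is a finite, possibly empty, union $\Lambda$ of disjoint essential simple closed curves such that $h_j$ converges, smoothly on compact subsets of $\Sigma\setminus\Lambda$, to a complete hyperbolic metric $h_\infty$. By the Deligne--Mumford compactness theorem (see \cite[Chapter IV]{hum97}), every sequence of hyperbolic metrics has a subsequence which becomes convergent after pulling back by suitable diffeomorphisms of $\Sigma$.

\begin{proposition}\label{proposition transplant}
Let $(\tau_j,H_j)$ be as in Lemma \ref{lemma intertwiner}, let $h_j$ be a convergent sequence of hyperbolic metrics, and let $\varepsilon>0$. If $j$ is large, then for every section $u$ of $\tau_j$ there is a section $\hat u$ of a multiple of $\lambda$ such that
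\[|\hat u|=|u|\ \text{ at every point},\qquad E_{h_j}(\hat u)\leq(1+\varepsilon)E_{h_j}(u).\]
\end{proposition}
\begin{proof}
Write $E$ and $\|\cdot\|$ for the energy and the $L^2$-norm with respect to $h_j$. Let $0<\delta\leq1/24$. It is enough to find $\hat u$ with $|\hat u|=|u|$ and
\begin{equation}\label{equation additive}
E(\hat u)\leq(1+\delta)E(u)+\delta\|u\|^2.
\end{equation}
Indeed, (\ref{equation regular}) gives $\frac14\|u\|^2\leq E(\hat u)$. So (\ref{equation additive}) implies $\|u\|^2\leq5E(u)$, and then $E(\hat u)\leq(1+6\delta)E(u)$.

Let $\mathcal A$ be a union of disjoint open annuli around the components of $\Lambda$. Since $h_\infty$ is complete, there are smooth functions $\chi_0,\chi_1$ on $\Sigma$ with $\chi_0^2+\chi_1^2=1$, such that $\chi_0$ has compact support $\Sigma_0\subset\Sigma\setminus\Lambda$, the support of $\chi_1$ lies in $\mathcal A$, and $|d\chi_0|^2+|d\chi_1|^2\leq\delta/4$ with respect to $h_j$ for all large $j$. The sections $v_i=\chi_iu$ satisfy
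\[E(v_0)+E(v_1)=E(u)+\int_\Sigma(|d\chi_0|^2+|d\chi_1|^2)|u|^2dA_{h_j}\leq E(u)+\tfrac\delta4\|u\|^2.\]
We shall find sections $\hat v_i$ of multiples of $\lambda$ with
\begin{equation}\label{equation pieces}
|\hat v_i|=|v_i|,\qquad E(\hat v_i)\leq(1+\delta)E(v_i)+\tfrac\delta2\|v_i\|^2.
\end{equation}
Then $\hat u=\hat v_0\oplus\hat v_1$ satisfies (\ref{equation additive}).

For $v_1$ we may work on one annulus at a time. Take a strip in $\wS$ above it, a generator $c$ of the stabilizer of the strip, and a smooth function $t$ on the strip with $t(cx)=t(x)+1$. Let $\beta\in C_c^\infty(\mathbb R)$ satisfy $\sum_{i\in\mathbb Z}\beta(\cdot+i)^2=1$. For an integer $M\geq1$ the function $\phi=M^{-1/2}\beta(t/M)$ satisfies $\sum_i\phi(c^ix)^2=1$, and $\sum_i|d\phi|^2(c^ix)\leq\delta/2$ over the support of $\chi_1$ once $M$ is large in terms of $h_j$. Extended by zero, $\phi v_1$ is a compactly supported $H_j$-valued function on $\wS$. It defines a section of a multiple of $\lambda$ which satisfies (\ref{equation pieces}).

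We turn to $v=v_0$. In this part, integrals refer to a fixed metric on $\Sigma$, to which the $h_j$ are uniformly equivalent on $\Sigma_0$. Fix a real $\psi\in C_c^\infty(\wS)$ whose translates $\psi_\gamma(x)=\psi(\gamma^{-1}x)$ satisfy $\sum_\gamma\psi_\gamma^2=1$. Let $U$ be a smooth closed disc containing its support, and let $B$ be the finite symmetric set of $\gamma$ with $\gamma U\cap U\neq\emptyset$.

Let $\eta>0$. Expand $v|_U$ in Neumann eigenfunctions of $U$, and let $W\subset H_j$ be spanned by the coefficients of the eigenfunctions with eigenvalue below $\eta^{-2}$. The dimension of $W$ is bounded independently of $j$ and $v$, and
\[\int_U\mathrm{dist}(v,W)^2\leq\eta^2\int_U|dv|^2.\]
For large $j$, let $J$ be given by Lemma \ref{lemma intertwiner}, and put $J_\gamma=\lambda(\gamma)J\tau_j(\gamma)^{-1}$. For $\gamma\in B$ we have $|(J_\gamma-J)v|\leq\eta|v|+2\,\mathrm{dist}(v,W)$, and hence
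\begin{equation}\label{equation defect}
\int_U|(J_\gamma-J)v|^2\leq8\eta^2\int_U(|v|^2+|dv|^2).
\end{equation}
For $x\in\wS$ define $I(x):H_j\to\Reg\oplus(\ell^2(\Gamma\times\Gamma)\otimes\Reg)$ by
\[I(x)=\Big(\sum_\gamma\psi_\gamma(x)^2J_\gamma,\ \ \big(2^{-1/2}\psi_\gamma(x)\psi_{\gamma'}(x)(J_\gamma-J_{\gamma'})\big)_{\gamma,\gamma'}\Big).\]
This is an isometry, because for vectors $x_\gamma$ and weights $p_\gamma\geq0$ of sum $1$,
\[\Big|\sum p_\gamma x_\gamma\Big|^2+\frac12\sum p_\gamma p_{\gamma'}|x_\gamma-x_{\gamma'}|^2=\sum p_\gamma|x_\gamma|^2.\]
With the diagonal action, the target is a multiple of $\lambda$, and $\hat v=Iv$ is a section of it with $|\hat v|=|v|$. We have $d\hat v=I\,dv+(dI)v$. Since $\sum_\gamma d(\psi_\gamma^2)=0$, the first component of $dI$ is $\sum_{\gamma,\gamma'}d(\psi_\gamma^2)\psi_{\gamma'}^2(J_\gamma-J_{\gamma'})$. Thus $|(dI)v|^2$ at $x$ is at most a constant times the sum of $|(J_\gamma-J_{\gamma'})v(x)|^2$ over the pairs with $x\in\gamma U\cap\gamma'U$. We integrate over $\Sigma$, unfold the sum over $\gamma'$, and apply (\ref{equation defect}). As $v$ is supported in $\Sigma_0$, this gives
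\[E(\hat v)^{1/2}\leq E(v)^{1/2}+A\eta\,\big(\|v\|^2+E(v)\big)^{1/2},\]
with $A$ independent of $\eta$, $j$ and $v$. For $\eta$ small enough we obtain (\ref{equation pieces}).
\end{proof}

\subsection{The main theorem}

The following implies Theorem \ref{theorem1}.

\begin{theorem}\label{theorem main}
Let $\varepsilon>0$. If $r$ is large, then $\lambda_0(g,\rho_r)\geq(1-\varepsilon)\lambda_0(\widetilde g)$ for every Riemannian metric $g$ on $\Sigma$.
\end{theorem}
\begin{proof}
Suppose that the inequality fails for pairs $(g_j,\rho_{r_j})$ with $r_j\to\infty$. Let $h_j$ be the hyperbolic metric conformal to $g_j$. We pass to a subsequence and pull everything back by diffeomorphisms so that $h_j$ is convergent. This replaces $\rho_{r_j}$ by $\tau_j=\rho_{r_j}\circ\alpha_j$ for some $\alpha_j\in\Aut(\Gamma)$, and changes neither side of the inequality. By Corollary \ref{corollary strong}, the $\tau_j$ converge strongly. For large $j$ and any section $u$ of $\tau_j$, Proposition \ref{proposition transplant}, inequality (\ref{equation regular}) and conformal invariance give
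\[\lambda_0(\widetilde g_j)\int_\Sigma|u|^2dA_{g_j}=\lambda_0(\widetilde g_j)\int_\Sigma|\hat u|^2dA_{g_j}\leq E_{g_j}(\hat u)\leq(1+\varepsilon)E_{g_j}(u).\]
Thus $\lambda_0(g_j,\tau_j)\geq(1-\varepsilon)\lambda_0(\widetilde g_j)$, a contradiction.
\end{proof}

\begin{corollary}\label{corollary hyperbolic}
As $r\to\infty$, $\lambda_0(h,\rho_r)$ tends to $1/4$ uniformly over all hyperbolic metrics $h$.
\end{corollary}
\begin{proof}
Only the upper bound remains. As above, it suffices to show that $\limsup\lambda_0(h_j,\tau_j)\leq1/4$ when $h_j$ is convergent and $\tau_j=\rho_{r_j}\circ\alpha_j$ with $r_j\to\infty$. Fix $x\in\Sigma\setminus\Lambda$ and $T>0$. Since $h_\infty$ is complete, the loops at $x$ of $h_j$-length at most $2T$ stay in a fixed compact subset of $\Sigma\setminus\Lambda$ for large $j$. They therefore represent elements of a fixed finite subset of $\Gamma$, and for large $j$ no non-trivial element of this subset lies in $K(r_j)$.

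The sections of $\tau_j$ are the sections of a flat line bundle on a cover of $K(r_j)\backslash\wS$, because $K(r_j)$ is characteristic. That cover contains an embedded open hyperbolic disc of radius $T$, on which the line bundle is trivial. Hence $\lambda_0(h_j,\tau_j)$ is at most the first Dirichlet eigenvalue of the disc, which tends to $1/4$ as $T\to\infty$.
\end{proof}

\section{Spherical area}\label{section area}

For a hyperbolic metric $h$, let $\mathcal E(h,\rho)$ be the infimum of $\frac12E_h(u)$ over the sections $u$ of $\rho$ with $|u|\equiv1$. Thus $\Area(\Sigma,\rho)=\inf_h\mathcal E(h,\rho)$. We use the following part of the main theorem of \cite{son24}.

\begin{theorem}[Song]\label{theorem song}
If finite dimensional unitary representations $\tau_j$ of $\Gamma$ converge strongly, then $\mathcal E(h,\tau_j)\to\frac\pi4|\chi(\Sigma)|$ for each fixed hyperbolic metric $h$.
\end{theorem}

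\begin{proof}[Proof of Theorem \ref{theorem3}]
Corollary \ref{corollary strong} and Theorem \ref{theorem song}, applied to any one metric, show that $\limsup_r\Area(\Sigma,\rho_r)\leq\frac\pi4|\chi(\Sigma)|$. In the other direction, every hyperbolic metric $h$ has area $2\pi|\chi(\Sigma)|$. By Theorem \ref{theorem main}, if $r$ is large then
\[\mathcal E(h,\rho_r)\geq\pi|\chi(\Sigma)|\,\lambda_0(h,\rho_r)\geq(1-\varepsilon)\frac\pi4|\chi(\Sigma)|\]
for all $h$ at once. Taking the infimum over $h$ completes the proof.
\end{proof}

\begin{thebibliography}{MPvH25}

\bibitem[AG\v{S}12]{ags12} G. Arzhantseva, E. Guentner and J. \v{S}pakula, \emph{Coarse non-amenability and coarse embeddings}, Geom. Funct. Anal. 22 (2012).

\bibitem[Bau67]{bau67} B. Baumslag, \emph{Residually free groups}, Proc. London Math. Soc. 17 (1967).

\bibitem[Bau62]{bau62} G. Baumslag, \emph{On generalised free products}, Math. Z. 78 (1962).

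\bibitem[BL06]{bl06} Y. Bilu and N. Linial, \emph{Lifts, discrepancy and nearly optimal spectral gap}, Combinatorica 26 (2006).

\bibitem[BC19]{bc19} C. Bordenave and B. Collins, \emph{Eigenvalues of random lifts and polynomials of random permutation matrices}, Ann. of Math. 190 (2019).

\bibitem[BM15]{bm15} K. Bou-Rabee and D. B. McReynolds, \emph{Extremal behavior of divisibility functions}, Geom. Dedicata 175 (2015).

\bibitem[CLP17]{clp17} E. Croot, V. Lev and P. Pach, \emph{Progression-free sets in $\mathbb Z_4^n$ are exponentially small}, Ann. of Math. 185 (2017).

\bibitem[EG17]{eg17} J. Ellenberg and D. Gijswijt, \emph{On large subsets of $\F_q^n$ with no three-term arithmetic progression}, Ann. of Math. 185 (2017).

\bibitem[GKM26]{gkm26} D. Gao, S. Kunnawalkam Elayavalli and M. Mj, \emph{Strongly converging unitary representations for extensions by exact groups}, arXiv:2607.29571.

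\bibitem[Gol97]{gol97} W. Goldman, \emph{Ergodic theory on moduli spaces}, Ann. of Math. 146 (1997).

\bibitem[Haa79]{haa79} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979).

\bibitem[Har88]{har88} P. de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris 307 (1988).

\bibitem[HP26]{hp26} L. Hatcher and B. Petri, \emph{Spectral gaps of double covers of hyperbolic surfaces}, arXiv:2610.07193.

\bibitem[HM23]{hm23} W. Hide and M. Magee, \emph{Near optimal spectral gaps for hyperbolic surfaces}, Ann. of Math. 198 (2023).

\bibitem[HMN25]{hmn25} W. Hide, J. Moy and F. Naud, \emph{On the spectral gap of negatively curved surface covers}, preprint (2025).

\bibitem[Hum97]{hum97} C. Hummel, \emph{Gromov's compactness theorem for pseudo-holomorphic curves}, Progr. Math. 151, Birkh\"auser, 1997.

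\bibitem[Klu25]{klu25} A. Klukowski, \emph{Simple closed curves, non-kernel homology and Magnus embedding}, J. Topol. (2025).

\bibitem[LM25]{lm25} L. Louder and M. Magee, \emph{Strongly convergent unitary representations of limit groups}, with an appendix by W. Hide and M. Magee, J. Funct. Anal. 288 (2025).

\bibitem[Mag25]{mag25} M. Magee, \emph{Strong convergence of unitary and permutation representations of discrete groups}, arXiv:2503.21619.

\bibitem[MPvH25]{mpvh25} M. Magee, D. Puder and R. van Handel, \emph{Strong convergence of uniformly random permutation representations of surface groups}, preprint (2025).

\bibitem[MP19]{mp19} J. Malestein and A. Putman, \emph{Simple closed curves, finite covers of surfaces, and power subgroups of $\mathrm{Out}(F_n)$}, Duke Math. J. 168 (2019).

\bibitem[MOP20]{mop20} S. Mohanty, R. O'Donnell and P. Paredes, \emph{Explicit near-Ramanujan graphs of every degree}, STOC 2020.

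\bibitem[OW20]{ow20} R. O'Donnell and X. Wu, \emph{Explicit near-fully X-Ramanujan graphs}, FOCS 2020.

\bibitem[PX02]{px02} D. Pickrell and E. Xia, \emph{Ergodicity of mapping class group actions on representation varieties, I. Closed surfaces}, Comment. Math. Helv. 77 (2002).

\bibitem[Sco78]{sco78} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978).

\bibitem[Son24]{son24} A. Song, \emph{Random harmonic maps into spheres}, arXiv:2402.10287.

\bibitem[Zar22]{zar22} M. Zargar, \emph{Random flat bundles and equidistribution}, preprint (2022).

\end{thebibliography}

\end{document}
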